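\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\OO}{\mathcal O}
\newcommand{\q}{\mathfrak q}
\newcommand{\al}{^{\mathrm a}}
\newcommand{\sep}{^{\mathrm{sep}}}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\no}[1]{{\bf[#1]}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

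\begin{document}
\title[Galois-invariant torsion in the Grothendieck group]
{On the Grothendieck group: Galois-invariant torsion and the failure of the
Mordell--Weil theorem for cycle classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Statement of results}
\medskip

Let $X$ be a smooth projective variety over a finitely generated field $k$,
with absolute Galois group $G_k$. The theorem of Mordell, Weil and N\'eron has
two forms: $\Pic(X)$ is finitely generated, and so is the group
$\Pic(X\sep)^{G_k}$ of rational divisor classes. Guralnick, Jaffe, Raskind and
Wiegand \cite[\S7]{GJRW} asked how much of the finiteness theory of $\Pic$
carries over to $K_0$ and to the Chow groups. That the first form carries over
is predicted by Bass's conjecture. We show that the second form does not.

Let $k$ be any infinite finitely generated field, such as $\Q$ or $\F_p(t)$,
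and let $n\ge2$ be invertible in $k$. We construct a smooth projective variety
$V$ over $k$ with the following properties.
\no1: Each of the groups
$$K_0(V\sep)^{G_k},\qquad \CH^3(V\sep)^{G_k},\qquad \Griff^3(V\sep)^{G_k}$$
contains an infinite direct sum of copies of $\Z/n$. In particular none of
them is finitely generated.
\no2: For every finite extension $L/k$, the cokernels of
$K_0(V_L)\to K_0(V\sep)^{G_L}$ and $\CH^3(V_L)\to\CH^3(V\sep)^{G_L}$ are
infinite. (For $\Pic$, the cokernel vanishes as soon as $V(L)$ is nonempty.)
\no3: The classes in \no1 all die on one finite \'etale cover of $V\sep$.
\no4: After a finite separable extension of $k$ one can take $\dim V=4$.
Codimension $3$ and dimension $4$ are the smallest possible.

It also follows that the first two conjectures of \cite[\S7]{GJRW}, on the
finiteness of $n$-torsion in $K_0$, fail over every algebraically closed field
which is not the algebraic closure of a finite field.

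We do not settle Bass's conjecture itself. Our classes are fixed by $G_k$, but
\no2 is proved by showing that they do not come from cycles over $k$.

Infinite torsion in Chow groups over algebraically closed fields of
characteristic zero goes back to Schoen \cite{Sc2,Sc3}. The new point here is
that infinitely many classes are fixed by the Galois group of a single global
field. Earlier work, and the ideas taken from it, are discussed in
\S\ref{complements}.

\medskip
\noindent{\bf Notation and conventions}
\medskip

For a field $k$ we fix closures $k\sep\subset k\al$ and put
$G_k=\Aut(k\al/k)$. The base changes of a $k$-scheme $X$ are $X\sep$ and
$X\al$. Varieties are geometrically integral. In characteristic $p$, base
change from $X\sep$ to $X\al$ is an isomorphism on Chow groups and on $K_0$
after inverting $p$. It therefore does not affect torsion of order prime to
$p$, and we work with $X\al$ from now on. The Griffiths group $\Griff^i(X\al)$
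consists of the cycles whose $\ell$-adic classes vanish for all $\ell$
invertible in $k$, modulo algebraic equivalence.

The letter $N$ denotes an integer invertible in the ground field, and
$\Lambda=\Z/N$. Cohomology is \'etale cohomology with coefficients in
$\Lambda$, unless something else is indicated. It is used only over fields
containing a fixed primitive $N$th root of unity $\zeta$, so we omit Tate
twists. Thus $H^1(k)=\Hom(G_k,\Lambda)=k^*/k^{*N}$. The Kummer class of a unit
$a$ is written $(a)$.

An abelian group $M$ is {\it $n$-large\/} if it contains an infinite direct
sum of copies of $\Z/n$. Suppose $M$ has finite exponent, so that it is a
direct sum of cyclic groups. Then $M$ is $n$-large if and only if, for each
prime power $\ell^a$ exactly dividing $n$, the $\ell$-primary part of
$\ell^{a-1}M$ is infinite. Hence such an $M$ is $n$-large if it has an
$n$-large quotient. The property also passes to subgroups of finite index and
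to quotients by finite subgroups.

\section{The character of an invariant cycle class}\label{character}

In this section we attach a character of $G_k$ to each Galois-invariant class
of one-cycles, given a suitable class in $H^3$. The construction is a dual
form of the method of Bloch and Esnault \cite{BE}. It is arranged so as to
apply to classes which do not descend to $k$.

Let $T$ be a proper $k$-scheme. A one-cycle $z=\sum m_iC_i$ on $T\al$ defines
a homomorphism
$$\deg_z:H^2(T\al)\to\Lambda,\qquad
\gamma\mapsto\sum m_i\,\mathrm{tr}(\gamma|_{\tilde C_i}),$$
where $\tilde C_i$ is the normalization of $C_i$. This is the class of $z$ in
\'etale homology. So it is compatible with $G_k$ and with proper push-forward,
and it vanishes if $z$ is algebraically equivalent on $T\al$ to $N$ times a
cycle.

Suppose that $\alpha\in H^3(T)$ dies in $H^3(T\al)$. The Hochschild--Serre
spectral sequence then gives a class $[\alpha]\in H^1(G_k,H^2(T\al))$. If
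$\deg_z$ is $G_k$-invariant, we put
$$\langle\alpha,z\rangle=\deg_z[\alpha]\in H^1(k).$$
The condition on $\alpha$ is automatic if $T$ is a curve. Thus
$\langle\alpha,z\rangle$ makes sense for any $k$-scheme $U$, any
$\alpha\in H^3(U)$, and any $G_k$-invariant one-cycle on $U\al$ with proper
support: take $T$ to be the support.

\begin{lemma}\label{formal}
The pairing is biadditive and commutes with extension of $k$. Moreover:
\begin{enumerate}
\item $\langle f^*\alpha,z\rangle=\langle\alpha,f_*z\rangle$ for a morphism
$f$ of proper $k$-schemes.
\item Let $L/k$ be finite and separable, and let $z$ be a $G_L$-invariant
cycle. The pairing of $\alpha$ with $\sum_{\sigma\in G_k/G_L}\sigma z$ is the
norm of $\langle\alpha,z\rangle\in L^*/L^{*N}$.
\item For $a\in k^*$ and $\rho\in H^2(T)$ one has
$\langle(a)\cup\rho,z\rangle=\pm\deg_z(\rho)\cdot(a)$, with a universal sign.
\end{enumerate}
\end{lemma}

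\begin{proof}
These follow from the naturality of the spectral sequence, from Shapiro's
lemma, and from the multiplicativity of the spectral sequence, respectively.
\end{proof}

\begin{definition}
Let $W$ be a proper $k$-scheme. A class $\alpha\in H^3(W)$ {\it vanishes on
surfaces\/} if it dies in $H^3(T\al)$ for every closed subscheme $T\subset W$
of dimension at most $2$.
\end{definition}

Write $A_1(W\al)$ for the group of one-cycles modulo algebraic equivalence.

\begin{proposition}\label{lambda}
Suppose that $\alpha\in H^3(W)$ vanishes on surfaces. There is a homomorphism
$$\lambda:\bigl(A_1(W\al)/N\bigr)^{G_k}\to H^1(k)$$
with the following property. If $T\subset W$ is closed of dimension at most
$2$, and $w$ is a one-cycle on $T\al$ whose class in $A_1(T\al)/N$ is
$G_k$-invariant, then $\lambda(w)=\langle\alpha|_T,w\rangle$.
\end{proposition}

\begin{proof}
Let $w$ be a cycle whose class in $A_1(W\al)/N$ is invariant. It has finitely
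many conjugates $\sigma w$, and each $\sigma w-w$ is algebraically equivalent
to $N$ times a cycle. These finitely many equivalences take place on a closed
subset of dimension at most $2$. Hence a subscheme $T$ as in the statement
exists. By (\ref{formal})(1), $\langle\alpha|_T,w\rangle$ is unchanged when
$T$ is enlarged. If $w'$ represents the same class as $w$, then
$\deg_w=\deg_{w'}$ on a large enough $T$. So $\lambda$ is well defined, and it
is clearly additive.
\end{proof}

We also write $\lambda$ for the induced map on $\CH_1(W\al)^{G_k}$. It has
finite image on the classes which descend:

\begin{proposition}\label{descend}
Let $k$ be a global field, let $W$ be smooth and projective, and let $\alpha$
vanish on surfaces. Let $L$ be a finitely generated extension field of $k$.
Let $I_L\subset\CH_1(W\al)^{G_k}$ consist of the classes whose image in
$\CH_1(W_{L\al})$ comes from $\CH_1(W_L)$. Then $\lambda(I_L)$ is finite.
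\end{proposition}

\begin{proof}
We first reduce to the case where $L/k$ is finite. Choose a transcendence
basis $t_1,\dots,t_d$ of $L/k$, and extend to $L\al$ the lexicographic
valuation $k(t_1,\dots,t_d)^*\to\Z^d$. On each finite extension of $L$ this is
a composite of discrete valuations, and the residue field $L_0$ of $L$ is
finite over $k$. Iterated specialization \cite[\S20.3]{Fu} gives a map
$\CH_1(W_{L\al})\to\CH_1(W\al)$. It is left inverse to base change, and it
carries classes from $W_L$ to classes from $W_{L_0}$. Hence
$I_L\subset I_{L_0}$.

Now let $L/k$ be finite. For some finite set $\Sigma$ of places of $k$, the
scheme $W$ extends to a proper scheme $\mathcal W$ over the ring $\OO$ of
$\Sigma$-integers, $N$ is a unit in $\OO$, and $\alpha$ extends to
$\mathcal W$. Let $w$ be a one-cycle on $W_L$. Let $R$ be the strict
henselization of $L$ at a prime not above $\Sigma$, and let $\mathcal C$ be
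the closure in $\mathcal W_R$ of the support of $w$. The special fibre of
$\mathcal C$ has dimension at most $1$, so $H^3(\mathcal C)=0$ by proper base
change. Hence $\langle\alpha,w\rangle$ is trivial on the inertia group.

So all the characters in $\lambda(I_L)$ are unramified outside one finite set
of places of $k$. Only finitely many elements of $k^*/k^{*N}$ have this
property.
\end{proof}

\section{Torsion cycles on a fourfold}\label{cycles}

Fix a characteristic and an integer $n\ge2$ prime to it. In characteristic
zero let $k_0=\Q$, and let $\theta$ be a prime number not dividing $n$. In
characteristic $p$ let $k_0=\F_p(\theta)$. In both cases let $C$ be a
completed algebraic closure of the $\theta$-adic completion of $k_0$, and
embed $k_0\al$ in $C$. Then $|n|=1$ in $C$.

Let $B=\PP^1$, with coordinate $t$. Let $Y\to B$ be the minimal elliptic
surface, defined over the prime field, with equation
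$$y^2+(1-t)xy-ty=x^3-tx^2 .$$
One computes
$$\Delta=t^5(t^2-11t-1),\qquad c_4=t^4-12t^3+14t^2+12t+1.$$
Put $B^\circ=\{t\ne\infty,\ \Delta\ne0\}$. In every characteristic $Y\al$ is a
rational surface of Picard number $10$, with fibres of type $I_5$ over $0$ and
$\infty$. So the zero section and the components of fibres generate a subgroup
of finite index in $\Pic(Y\al)$. Call the index $c$. Over $\Z[1/5]$, the
curve $B^\circ$, with the point $P=(0,0)$, represents elliptic curves with a
point of exact order $5$.

Put
$$b_0=\theta\in B^\circ(k_0),\qquad E=Y_{b_0},\qquad X=Y\times E.$$
We regard the threefold $X$ as a $B$-scheme, with fibres $X_b=Y_b\times E$.

\begin{definition}
A {\it special pair\/} $(b,\phi)$ consists of a point
$b\in B^\circ(k_0\sep)$ and an isogeny $\phi:E\to Y_b$ defined over
$k_0\sep$. Let $\Gamma_\phi=\{(\phi(e),e)\}\subset X_b$, and put
$$z(b,\phi)=c\,(\Gamma_\phi-\Gamma_{-\phi}).$$
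\end{definition}

\begin{lemma}\label{trivial}
The cycle $z(b,\phi)$ is rationally equivalent to zero on $X\al$.
\end{lemma}

\begin{proof}
Since $Y\al$ is a rational surface,
$\CH_*(X\al)=\CH_*(Y\al)\otimes\CH_*(E\al)$. So we may write
$$\Gamma_\phi-\Gamma_{-\phi}=m\,(\mathrm{pt}\times E)+\sum_iL_i\times\delta_i,$$
where the $L_i$ form a basis of $\Pic(Y\al)$ and $\delta_i\in\Pic(E\al)$.
Pushing forward to $E$ gives $m=0$. Applying both sides, as correspondences,
to $L\in\Pic(Y\al)$ gives
$$\phi^*L-(-\phi)^*L=\sum_i(L\cdot L_i)\,\delta_i.$$
The left side vanishes if $L$ is the zero section or a component of a fibre.
Hence it vanishes on $c\Pic(Y\al)$. The intersection form is unimodular, so
$c\,\delta_i=0$ for all $i$.
\end{proof}

The curve $E$ has multiplicative reduction at $\theta$. Thus over $C$ it is a
Tate curve $\Gm/Q^\Z$. Let $N$ be a power of $n$, and let
$b_1\in B^\circ(k_0)$ be a point different from $b_0$. Both will be chosen
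later. Let $k_1$ be a finite separable extension of $k_0$ over which $E[N]$ is
constant, so that $\zeta\in k_1$. Let $g\in E[N]$ be the class of an $N$th
root of $Q$, and put $F=E/\langle g\rangle$. Put
$$u=\frac{t-b_0}{t-b_1},\qquad B_u=B-\{b_0,b_1\},\qquad U=X\times_BB_u .$$
Let $B'\to B$ be the cyclic cover obtained by extracting an $N$th root of $u$.

Let the generator of $\Lambda$ act on $B'$ by multiplying this root by
$\zeta$, and on $E$ by translation by $g$. The diagonal action is free. Define
$$S=(B'\times E)/\Lambda,\qquad W=X\times_BS,$$
and let $f:S\to F$ and $h:W\to X$ be the natural maps. The map $S\to B$ is
flat, and it is smooth over $B_u$. For $b\in B_u(k_1\al)$ the fibre $S_b$ is
isomorphic to $E\al$, and $f:S_b\to F\al$ is \'etale of degree $N$. The
$\Lambda$-torsor
$$\mathcal P:B'\times E\to S$$
has two descriptions: it is the pull-back of $E\to F$, and over $B_u$ it is
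the pull-back of the Kummer torsor $(u)$.

The fourfold $W$ is smooth over $S$ above $B^\circ$, and it is smooth over $X$
above $B_u$. So $W$ is a smooth projective variety over $k_1$. For a special
pair with $b\in B_u$, choose a point $s\in S_b(k_1\al)$ and put
$$w(b,\phi)=z(b,\phi)\times\{s\}\quad\text{on}\quad W_b=X_b\times S_b.$$

\begin{proposition}\label{torsion}
The class of $w(b,\phi)$ in $\CH_1(W\al)$ is independent of $s$, and it is
killed by $N$. It dies on a finite \'etale cover of $W$ which does not depend
on $(b,\phi)$.
\end{proposition}

\begin{proof}
Write $z=z(b,\phi)$. The map $h$ is flat, so $h^*z=z\times S_b$ is zero in
$\CH_2(W\al)$ by (\ref{trivial}). Intersect with the pull-back of a divisor
class $\delta$ on $F\al$. We get
$$z\times(f|_{S_b})^*\delta=0\quad\text{in }\CH_1(W\al).$$
Pull-back maps $\Pic^0(F\al)$ onto $\Pic^0(S_b)$, which gives the independence
of $s$. Taking $\delta$ to be a point then gives $N\,w(b,\phi)=0$.

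Put $X'=X\times_BB'$. The pull-back of $\mathcal P$ is a cover
$X'\times E\to W$. Precede it by multiplication by $N$ on the last factor. Let
$(b_i',e+ig)$, $i\in\Lambda$, be the points of $B'\times E$ above $s$, and let
$z_i$ be the copy of $z$ in the fibre of $X'$ over $b_i'$. The pull-back of
$w(b,\phi)$ is $\sum_iz_i\times[N]^*(e+ig)$. The class of $[N]^*(e+ig)$ does
not depend on $i$. The cycle $\sum_iz_i$ is the pull-back of $z$ to $X'$, so
its class is zero.
\end{proof}

Let $\Phi$ be a finite $G_{k_1}$-stable set of special pairs lying over $B_u$.
Write $z_\Phi$ and $w_\Phi$ for the sums of the corresponding cycles. The
cycle $z_\Phi$ is $G_{k_1}$-invariant. The conjugates of the cycle $w_\Phi$
differ from it only in the choice of the points $s$. By (\ref{torsion}),
$$w_\Phi\in\CH_1(W\al)^{G_{k_1}},\qquad N\,w_\Phi=0.$$
The problem is to show that infinitely many of these classes are distinct.

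\section{A class which vanishes on surfaces}\label{analytic}

We use Berkovich analytic spaces over $C$. For such a space $Z$, write $|Z|$
for the underlying topological space, and $H^i(|Z|)$ for its sheaf cohomology
with coefficients in $\Lambda$. There is a natural map $H^i(|Z|)\to H^i(Z)$,
and likewise for cohomology with supports in a closed subset. These maps
respect pull-backs and cup products. Call a $\Lambda$-torsor on $Z$
{\it topological\/} if it is locally trivial on $|Z|$. It then defines a class
in $H^1(|Z|)$. We need three facts.

\begin{enumerate}
\item[(B1)] If $Z$ is of finite type over $k_0\al$, then
$H^i(Z)\to H^i(Z\an)$ is bijective, because $|N|=1$ \cite[\S7.5]{Be2}. By the
five lemma, the same holds with supports in a Zariski closed subset.
\item[(B2)] If $Z$ is projective of dimension $d$, then $|Z\an|$ is a compact
Hausdorff space of dimension $d$, and $H^i(|Z\an|)=0$ for $i>d$
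\cite[3.4.8]{Be1}, \cite[1.2.18]{Be2}.
\item[(B3)] A finite \'etale cover which splits over the completed residue
field of a point splits over an open neighbourhood of it \cite[3.4.1]{Be2}.
\end{enumerate}

The uniformization $\Gm\an\to E\an$ is a topological covering. So the
connected cyclic covers $\Gm/Q^{m\Z}\to E$ are topological. For each prime
$\ell\mid n$ they define a nonzero element
$$x_\ell\in H^1(E\al,\Z_\ell).$$
Let $x\in H^1(E\al)$ be the class with $m=N$. The cover
$E\to F=\Gm/(Q^{1/N})^\Z$ is topological for the same reason, and therefore so
is $\mathcal P$.

\begin{proposition}\label{alpha}
Given $N$, one can choose $b_1$ and $k_1$ so that there are classes
$\alpha\in H^3(W)$ and $\alpha_0\in H^3(U)$ with the following properties:
\begin{enumerate}
\item $\alpha$ vanishes on surfaces;
\item the restriction of $\alpha$ to $h^{-1}(U)$ is $h^*\alpha_0$;
\item the residue of $\alpha_0$ along $X_{b_0}=E\times E$ has image
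$\pm\,x\times x$ in $H^2(E\al\times E\al)$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to construct the classes over $k_0\al$. The classes and the
relation (2) then descend to a finite separable extension of $k_1$, which we
rename $k_1$. By (B1) we may work with analytic spaces. For a $B$-scheme $Z$
and a subset $D\subset B\an$, write $Z_D$ for the preimage of $D$ in $Z\an$.

\smallskip\noindent{\bf Step 1. Spreading out $x$.}
Let $\tilde B\to B^\circ$ be a finite \'etale cover on which $Y[N]$ is
constant, and choose $\tilde b_0$ above $b_0$. Multiplication by $N$ on
$Y\times_B\tilde B$ is an $E[N]$-torsor, and $x$ is a character of $E[N]$. So
$x$ extends to a $\Lambda$-torsor $\tilde x$ on $Y\times_B\tilde B$.

Let $D\subset(B^\circ)\an$ be an open disc with centre $b_0$, small enough to
lift isomorphically to a neighbourhood $\tilde D$ of $\tilde b_0$. We may then
regard $\tilde x$ as a torsor on $Y_D$. By (B3) it is locally trivial near
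each point of the fibre $E\an$. Since $|Y\an|$ is compact, we may shrink $D$
so that $\tilde x$ is topological on all of $Y_D$. Put
$$r=\tilde x\times x\in H^2(|X_D|).$$

\smallskip\noindent{\bf Step 2. A class with compact support in $D$.}
Choose $b_1\in k_0$ different from $b_0$ and lying in $D$. Let $D_0\subset D$
be the closed disc $|t-b_0|\le|b_1-b_0|$. Outside $D_0$ we have $|u-1|<1$, so
the binomial series gives an $N$th root of $u$ there.

A torsor, together with a section over the complement of a closed subset,
defines a class in $H^1$ with supports in that subset. So the Kummer torsor
with this root defines a class $\kappa\in H^1_{D_0\cap B_u\an}(B_u\an)$. The
root also gives a section of $\mathcal P$ outside $S_{D_0}$. As $\mathcal P$
is topological, we obtain
$$\kappa_S\in H^1_{S_{D_0}}(|S\an|).$$
Over $B_u$, the \'etale class defined by $\kappa_S$ is the pull-back of
$\kappa$.

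\smallskip\noindent{\bf Step 3. The classes.}
Omitting pull-backs from the notation, and using excision, we have
\begin{align*}
\kappa_S\cup r&\in H^3_{W_{D_0}}(|W_D|)=H^3_{W_{D_0}}(|W\an|),\\
\kappa\cup r&\in H^3_{U_{D_0}}(U_D)=H^3_{U_{D_0}}(U\an).
\end{align*}
Let $\alpha\in H^3(W\an)$ and $\alpha_0\in H^3(U\an)$ be their images.
Property (2) follows from Step 2. The class $\alpha$ comes from
$H^3(|W\an|)$, so (1) follows from (B2).

For (3), consider on $U\times_B\tilde B$ the algebraic cohomology class
$$\beta=\alpha_0-(u)\cup(\tilde x\times x).$$
It vanishes over $\tilde D\cap(B_u\times_B\tilde B)\an$. So its boundary, in
analytic cohomology with supports in the fibre over $\tilde b_0$, is zero. By
(B1) the residue of $\beta$ along that fibre is zero. Since $u$ has a simple
zero at $\tilde b_0$, the residue of $(u)\cup(\tilde x\times x)$ is
$\pm\,x\times x$.
\end{proof}

Fix such choices, and let $\lambda$ be the homomorphism attached to $\alpha$
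by (\ref{lambda}).

\begin{corollary}\label{compute}
We have $\lambda(w_\Phi)=\langle\alpha_0,z_\Phi\rangle$.
\end{corollary}

\begin{proof}
Let $Z\subset U$ be the curve on which $z_\Phi$ is supported, and put
$T=h^{-1}(Z)$. Then $T\al$ is the disjoint union of the surfaces
$Z_b\times S_b$. The curves $S_b$ are connected, so the conjugates of $w_\Phi$
are algebraically equivalent to $w_\Phi$ on $T\al$. Since
$h_*w_\Phi=z_\Phi$, we get
$$\lambda(w_\Phi)=\langle h^*\alpha_0,w_\Phi\rangle
=\langle\alpha_0,z_\Phi\rangle.\qedhere$$
\end{proof}

\section{Isogenies which lift Frobenius}\label{ramification}

We now make $\lambda(w_\Phi)$ ramify at a prescribed prime. Producing
ramification from the congruence relation on a modular curve is an idea
familiar from the work of Kolyvagin \cite{Ko} and Flach \cite{Fl}.

Let $\OO$ be the ring of $\Sigma$-integers of $k_1$, where $\Sigma$ is a
finite set of places so large that the following hold.
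\begin{itemize}
\item $N$ is a unit in $\OO$, and so is $30$ in characteristic zero.
\item The primes of $\OO$ are unramified over $k_0$.
\item The points $b_0$ and $b_1$ extend to disjoint sections of $B^\circ_\OO$.
\item Let $\mathcal X\to B^\circ_\OO$ be the abelian scheme extending $X$
which is given by the Weierstrass equations. Then $\alpha_0$ extends to the
complement in $\mathcal X$ of the fibres over these two sections.
\end{itemize}

Let $\q$ be a place of $k_0\al$ above a prime of $\OO$. Let
$R\subset k_0\al$ be the corresponding strict henselization of $\OO$, and let
$K$ be its fraction field. Normalize $\ord_\q$ so that $\ord_\q(K^*)=\Z$. It
induces a map $\ord_\q:H^1(k_1)\to\Lambda$, which vanishes on characters
unramified at $\q$.

Let $E_\q$ be the geometric reduction of $E$. We identify the cohomology of
$E_\q$ with that of $E\al$, and $H^2(E_\q)$ with $\Lambda$. If $(b,\phi)$ is a
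special pair and $b\equiv b_0$ modulo $\q$, then $\phi$ reduces to an
endomorphism of $E_\q$.

\begin{proposition}\label{residue}
Let $\Phi$ be a finite $G_{k_1}$-stable set of special pairs over $B_u$.
Suppose that all of them reduce modulo $\q$ to the same pair $(b_0,\pi)$. Put
$e=\sum_{(b,\phi)\in\Phi}\ord_\q(b-b_0)$. Then
$$\ord_\q\lambda(w_\Phi)=\pm\,2c\,e\,(\pi^*x\cup x).$$
\end{proposition}

\begin{proof}
Let $A$ be the strict henselization of $B^\circ_\OO$ at the reduction of
$b_0$. Let $Z\subset\mathcal X_A$ be the divisor $t=b_0$, so that
$Z=E_R\times_RE_R$. By proper and smooth base change, the maps
$$H^2(\mathcal X_A)\to H^2(Z)\to H^2(E\al\times E\al)$$
are bijective. Let $\rho\in H^2(\mathcal X_A)$ correspond to $x\times x$.
Purity gives an exact sequence
$$H^3(\mathcal X_A)\to H^3(\mathcal X_A-Z)\to H^2(Z).$$
By (\ref{alpha})(3), it follows that on $\mathcal X_A-Z$ we have
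$$\alpha_0=\pm\,(t-b_0)\cup\rho+\alpha_1,\qquad\alpha_1\in H^3(\mathcal X_A).$$

Let $(b,\phi)\in\Phi$. Let $K'$ be its field of definition over $K$, and let
$R'$ be the valuation ring of $K'$. The point $b$ gives a local homomorphism
$A\to R'$. The isogenies $\pm\phi$ extend over $R'$, so their graphs extend to
maps $E_{R'}\to\mathcal X_A$. The class $\alpha_1$ pulls back to zero, because
$H^3(E_{R'})=0$. The degree of the pull-back of $\rho$ can be computed on the
special fibre. It is $\pi^*x\cup x$ for $\phi$, and $-\pi^*x\cup x$ for
$-\phi$. By (\ref{formal})(3),
$$\langle\alpha_0,z(b,\phi)\rangle=\pm\,2c\,(\pi^*x\cup x)\cdot(b-b_0)
\quad\text{in }H^1(K'),$$
with a sign independent of the pair. Now take norms to $K$, using
(\ref{formal})(2), add over the $G_K$-orbits in $\Phi$, and apply
(\ref{compute}).
\end{proof}

Let $q$ be the place of $k_0$ below $\q$. Let $\pi_\q$ be the Frobenius
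endomorphism of $E_\q$ relative to the residue field of $q$. (It is essential
to use $k_0$ here: the Frobenius relative to $k_1$ fixes $x$.) Call $\q$
{\it admissible\/} if $E$ has good reduction at $q$ and, in characteristic
zero, the reduction is supersingular.

\begin{proposition}\label{lift}
Let $\q$ be an admissible place above a prime of $\OO$. There is a finite
$G_{k_0}$-stable set $\Phi_\q$ of special pairs over $B_u$, all reducing to
$(b_0,\pi_\q)$, for which $e=1$.
\end{proposition}

\begin{proof}
In characteristic $p$, let $p^d$ be the order of the residue field of $q$.
Take the single pair in which $b=\theta^{p^d}$ and $\phi:E\to E^{(p^d)}=Y_b$
is the relative Frobenius. The function $b-b_0=\theta^{p^d}-\theta$ has a
simple zero at $q$, so $e=1$.

In characteristic zero $q$ is a prime number. For each of the $q+1$ subgroups
$H\subset E(k_0\al)$ of order $q$, there is a unique point $b_H\in B^\circ$
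and a unique isomorphism $E/H\cong Y_{b_H}$ respecting the marked points of
order $5$. Let $\phi_H:E\to Y_{b_H}$ be the resulting isogeny. The pairs
$(b_H,\phi_H)$ form a $G_\Q$-stable set $\Phi_\q$. The only subgroup scheme of
order $q$ in $E_\q$ is the kernel of $\pi_\q$, and $\pi_\q$ fixes $P$. So
every pair reduces to $(b_0,\pi_\q)$.

To find $e$, let $\mathcal M$ be the $R$-scheme classifying elliptic curves
with a point of order $5$ and a subgroup scheme of order $q$. Let
$t_1,t_2:\mathcal M\to B^\circ_R$ record the curve and its quotient. We use
the following facts \cite[5.1.1, 13.4.7]{KM}. The scheme $\mathcal M$ is
regular, and $t_1$ is finite and flat of degree $q+1$. The special fibre
consists of two smooth curves crossing transversally at the supersingular
points. On one of them $t_1$ is an isomorphism and $t_2$ is purely inseparable
of degree $q$. On the other the roles are exchanged.

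It follows that $t_1-b_0$ and $t_2-b_0$ span the two-dimensional cotangent
space of the special fibre at the point $(E_\q,P,\ker\pi_\q)$. So they form a
regular system of parameters of $\mathcal M$ there. Hence the fibre $t_1=b_0$,
which has only this closed point, is the spectrum of a discrete valuation
ring. This ring is totally ramified of degree $q+1$ over $R$, with uniformizer
$t_2-b_0$. Thus $\ord_\q(b_H-b_0)=1/(q+1)$ for every $H$, and $e=1$.

In both characteristics each point $b$ that occurs is congruent to $b_0$ and
different from it. So it lies in $B_u$.
\end{proof}

The next lemma involves only $E$, and not $N$, $b_1$ or $k_1$.

\begin{lemma}\label{primes}
For each prime $\ell\mid n$ there are an integer $a_\ell$ and admissible
places $\q$, lying above infinitely many places of $k_0$, such that
$\pi_\q^*x_\ell\cup x_\ell$ is not divisible by $\ell^{a_\ell+1}$ in
$H^2(E\al,\Z_\ell)$.
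\end{lemma}

\begin{proof}
Let $\mathcal G$ be the image of $G_{k_0}$ in the automorphism group of
$H^1(E\al,\Z_\ell)$. The $j$-invariant of $E$ is not integral at $\theta$. So
$\mathcal G$ contains an open subgroup of $\mathrm{SL}_2(\Z_\ell)$, by Serre
\cite[IV, 2.2]{Se} in characteristic zero and by Igusa \cite{Ig} in
characteristic $p$. In particular the line spanned by $x_\ell$ has an infinite
orbit. For $q\ne\ell$ of good reduction, $\pi_\q^*\in\mathcal G$ is the
geometric Frobenius at $\q$. Changing $\q$ above $q$ moves it through its
conjugacy class.

It suffices to find $\gamma\in\mathcal G$ with $\gamma x_\ell\cup x_\ell\ne0$
which is a limit of elements $\pi_\q^*$, for admissible $\q$ above distinct
places of $k_0$. In characteristic $p$ every element of $\mathcal G$ is such a
limit, by Chebotarev's theorem. In characteristic zero there are infinitely
many supersingular primes, by Elkies \cite{El}. For those greater than $3$,
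$\pi_\q^*$ has trace zero. Since $\mathcal G$ is compact, some such limit
$\gamma$ exists and has trace zero. It is not a scalar, so it has at most two
eigenlines. After conjugating $\gamma$ in $\mathcal G$, the element $x_\ell$
lies on neither.
\end{proof}

\section{Finitely generated fields}\label{main-section}

\begin{theorem}\label{main}
Let $k$ be a field which is not algebraic over a finite field, and let
$n\ge2$ be invertible in $k$. There is a smooth projective variety $V$ over
$k$ with the following properties.
\begin{enumerate}
\item The groups $\CH^3(V\al)^{G_k}$, $\Griff^3(V\al)^{G_k}$ and
$K_0(V\al)^{G_k}$ are $n$-large.
\item If $k$ is finitely generated, then for every finite extension $L/k$ the
cokernels of
$$\CH^3(V_L)\to\CH^3(V\al)^{G_L}\quad\text{and}\quad
K_0(V_L)\to K_0(V\al)^{G_L}$$
are $n$-large.
\item There is a finite \'etale cover $V'\to V\al$ such that the kernels of
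$\CH^3(V\al)^{G_k}\to\CH^3(V')$ and $K_0(V\al)^{G_k}\to K_0(V')$ are
$n$-large.
\end{enumerate}
After replacing $k$ by a finite separable extension, one may take $\dim V=4$.
\end{theorem}

\noindent{\bf Affine version of Theorem \ref{main}.}
{\it Let $k$ be an infinite finitely generated field. There are a smooth
finitely generated $k$-algebra $A$ and pairwise nonisomorphic projective
modules $P_1,P_2,\dots$ over $A\otimes_kk\al$, all of the same rank, with the
following properties. Each $P_j$ is isomorphic to all of its Galois
conjugates. All the $P_j$ become free over one faithfully flat finite \'etale
extension. For each finite extension $L/k$, only finitely many of them are
defined over $L$.}
\medskip

\begin{proof}[Proof (of \ref{main})]
The field $k$ contains a field $k_0$ as in \S\ref{cycles}. Embed $k_0\al$ in
$k\al$.

\smallskip\noindent{\bf Step 1. Infinitely many characters.}
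Choose the integers $a_\ell$ as in (\ref{primes}). Then choose a power $N$ of
$n$ such that
$$\ord_\ell(N)\ge\ord_\ell(8cn)+a_\ell\qquad\text{for all }\ell\mid n.$$
Finally choose $b_1$, $k_1$ and $\alpha$ as in (\ref{alpha}). Let
$M\subset\CH_1(W\al)^{G_{k_1}}$ be the subgroup generated by all the classes
$w_\Phi$. By (\ref{torsion}) it is killed by $N$, and it dies on a finite
\'etale cover.

We claim that $4\lambda(M)$ is $n$-large. Let $\ell^a$ exactly divide $n$. Let
$\q$ be one of the places in (\ref{primes}), lying above a prime of $\OO$. By
(\ref{residue}) and (\ref{lift}),
$$\ord_\q\bigl(4\ell^{a-1}\lambda(w_{\Phi_\q})\bigr)
=\pm\,8c\,\ell^{a-1}(\pi_\q^*x\cup x).$$
By the choice of $N$, this has nonzero $\ell$-primary component in $\Lambda$.
So the $\ell$-primary part of $4\ell^{a-1}\lambda(M)$ contains characters
ramified at infinitely many different primes. A single character is ramified
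at only finitely many, so that group is infinite. This proves the claim.

\smallskip\noindent{\bf Step 2. Passing to $K_0$.}
Let $F^i\subset K_0(W\al)$ be the filtration by codimension of support. The
rule $[Z]\mapsto[\OO_Z]$ defines a homomorphism $\CH_1(W\al)\to F^3/F^4$
\cite[15.1.5]{Fu}. The duality $\xi\mapsto\xi^\vee$ fixes the class of a
point, since $\dim W=4$, and so it fixes $F^4$. Hence there is an equivariant
homomorphism
$$\psi:\CH_1(W\al)\to K_0(W\al),\qquad\psi[Z]=[\OO_Z]-[\OO_Z]^\vee,$$
where $Z$ is an integral curve. The same formula on a finite \'etale cover
commutes with pull-back. For such a $Z$ the classes $c_1[\OO_Z]$ and
$c_2[\OO_Z]$ vanish, and $c_3[\OO_Z]=2[Z]$ \cite[15.3.1, 15.3.6]{Fu}. So $c_3$
is additive on the image of $\psi$, and
$$c_3(\psi(w))=4w.$$

\smallskip\noindent{\bf Step 3. The fourfold.}
Suppose that $k\supset k_1$, and take $V=W_k$. An extension of algebraically
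closed fields induces injections on $\CH_1$, $A_1$ and $K_0$, by
specialization. So we may regard $M$ and $\psi(M)$ as subgroups of
$\CH^3(V\al)^{G_k}$ and $K_0(V\al)^{G_k}$. They have finite exponent, and both
map onto $4\lambda(M)$. So both are $n$-large. This gives (3), and (1) for
$\CH^3$ and $K_0$.

The cycle classes of elements of $M$ lie in the torsion subgroup of
$\prod_{\ell\mid n}H^6(V\al,\Z_\ell(3))$, which is finite. So a subgroup of
finite index in $M$ is homologically trivial. Since $\lambda$ factors through
algebraic equivalence, the image of this subgroup in $\Griff^3(V\al)^{G_k}$ is
$n$-large. This completes (1).

For (2), let $M_L\subset M$ consist of the classes which come from
$\CH^3(V_L)$. By (\ref{descend}), $\lambda(M_L)$ is finite. Hence $M/M_L$ is
$n$-large. If $w\in M$ and $\psi(w)$ comes from $K_0(V_L)$, then
$4w=c_3(\psi(w))$ lies in $M_L$. So the image of $\psi(M)$ in the second
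cokernel maps onto a quotient of $4\lambda(M)$ by a finite subgroup. It is
therefore $n$-large.

\smallskip\noindent{\bf Step 4. The ground field itself.}
For general $k$, let $V$ be the base change to $k$ of the Weil restriction of
$W$ from $k_1$ to $k_0$. It is a smooth projective variety. Geometrically it
is the product of the conjugates $\tau W$, where $\tau$ runs through
$G_{k_0}/G_{k_1}$. Send each class $w$ in $M$ or in $\psi(M)$ to
$$\sum_\tau\mathrm{pr}_\tau^*(\tau w).$$
This class is $G_k$-invariant, and it dies on the product of the conjugates of
the cover in Step 1. Its restriction to a slice $W\times\{\mathrm{pt}\}$ is
$w$, since the other terms have positive codimension, or rank zero, and are
pulled back through a point. The slice is defined over a finite extension of
$k$. So (1), (2) and (3) follow as in Step 3.
\end{proof}

\begin{proof}[Proof (of the affine version)]
Take any $n\ge2$ invertible in $k$, and let $V$ be as above. By Jouanolou's
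lemma \cite[1.5]{Jo} there is an affine torsor $\Spec(A)\to V$ under a vector
bundle. Then $K_0(A\otimes_kL)=K_0(V_L)$ for every extension $L$. Fix
$r>\dim A$. By the theorems of Serre and Bass \cite[Ch.\ IV]{Ba1}, each class
of rank $r$ in $K_0(A\otimes_kk\al)$ is the class of a projective module,
unique up to isomorphism. Uniqueness also holds over finite \'etale
extensions.

Choose $w_j\in M$ such that the characters $4\lambda(w_j)$ are distinct. Let
$P_j$ be the module whose class is $r$ plus the class on $V\al$ attached to
$\psi(w_j)$. The $P_j$ are nonisomorphic because the $4w_j$ are distinct. The
first two properties follow from uniqueness. The third follows from
(\ref{descend}), as in Step 3.
\end{proof}

\section{Complements}\label{complements}

We first note that the codimension and dimension in (\ref{main}) are sharp.

\begin{corollary}\label{sharp}
Let $k$ be an infinite finitely generated field, let $n\ge2$ be invertible in
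$k$, and let $0\le i\le d$. The following are equivalent:
\begin{enumerate}
\item for every finite extension $L/k$ and every smooth projective $L$-variety
$X$ of dimension $d$, the $n$-torsion of $\CH^i(X\al)^{G_L}$ is finite;
\item $i\le2$ or $i=d$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (2), even $\CH^i(X\al)$ has finite $n$-torsion. This is classical for
$i\le1$. It is due to Merkurjev and Suslin \cite[\S18]{MS} for $i=2$, and it
follows from Roitman's theorem \cite{Bl} for $i=d$. If $3\le i\le d-1$, take
the product of the fourfold of (\ref{main}) with $\PP^{d-4}$, and use the
projective bundle formula.
\end{proof}

The following table shows what happens for $K_0$ and $\CH^3$ to four of the
finiteness properties of $\Pic$. Here $X$ is smooth and projective over an
infinite finitely generated field $k$, and $n$ is invertible in $k$.

\begin{center}\small
\begin{tabular}{l|c|c}
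 & $\Pic$ & $K_0$ and $\CH^3$\\ \hline
finitely generated over $k$ & true & open\\
invariants over $k\sep$ finitely generated & true & false\\
invariants descend after a finite extension & true & false\\
finite $n$-torsion over $k\al$ & true & false
\end{tabular}
\end{center}

\noindent
The last line for $\Pic$ is a case of \cite[2.4]{GJRW}, and its analogue for
$K_0$ is the content of the first two conjectures in \cite[\S7]{GJRW}. Part
(3) of (\ref{main}) shows that the finiteness of the kernel under a finite
\'etale cover \cite[1.7]{GJRW} also fails for $K_0$, even on Galois-invariant
classes.

\begin{remark}
The fibres of $W\to F$ are copies of the threefold $X'$, which is the product
of an elliptic surface and an elliptic curve. We may choose all the points $s$
in one such fibre, and $\lambda$ kills multiples of $N$. So
$\CH^2(X'^{\,\mathrm a})/\ell$ is infinite for every prime $\ell\mid n$. This
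holds over the algebraic closure of $\F_p(\theta)$ as well as over that of
$\Q$.
\end{remark}

We turn to earlier work. Bloch and Esnault \cite{BE} used $p$-adic Hodge
theory to find cohomology classes modulo $p$ which are not supported on a
divisor. Combining this with Galois cohomology, they found cycles which are
not divisible by $p$. Schoen \cite{Sc3} applied their method to cycles in the
fibres of a product of elliptic surfaces, and showed that $\CH^2/\ell$ can be
infinite over $\bar\Q$. Further examples are due to Rosenschon and Srinivas
\cite{RoSr}, Totaro \cite{To} and Scavia \cite{Sca}. Schoen's theorem on
exterior products \cite{Sc2} converts these into infinite torsion in $\CH^3$
over larger algebraically closed fields. Schreieder \cite{Sch} and Alexandrou
\cite{Al} obtained infinite torsion in the Griffiths groups of complex
fivefolds. In those constructions the field of definition of the cycles grows,
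and the classes are not shown to be fixed by any one open subgroup of the
Galois group.

Several of our ingredients have precedents. Schoen \cite{Sc1} produced torsion
in Griffiths groups by passing to a free quotient. The graphs $\Gamma_\phi$
are of the same kind as the generalized Heegner cycles of \cite{BDP}.
Degenerating elliptic curves in order to keep a cup product alive is a method
of Gabber \cite[Appendix]{CT}, used for cycles by Benoist and Ottem
\cite{BO}. In \S\ref{analytic} it takes the place of $p$-adic Hodge theory,
which is why the argument works for all $n$ and in positive characteristic.

On the side of Galois descent, the torsion of $\CH^2(X\al)^{G_k}$ is finite
when $k$ is a number field \cite{CR}, and R\"ossler and Szamuely \cite{RS}
studied such finiteness over the maximal cyclotomic extension. Pirutka
\cite{Pi} showed that $\CH^2(X)\to\CH^2(X\al)^{G_k}$ need not be surjective
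over a finite field. For recent work on this cokernel, see \cite{Kw}. We know
of no earlier example, over a finitely generated field, in which the
Galois-invariant torsion of a Chow group is infinite.

Two cases lie outside our method. By (\ref{descend}), $\lambda$ takes only
finitely many values on the cycles defined over a given finitely generated
field. So it cannot disprove Bass's conjecture \cite[\S9.1]{Ba2}. The method
also needs a nontrivial valuation on the ground field, which leaves the
following question.

\begin{problem}
Let $X$ be smooth and projective over a finite field $k$, and let $n$ be
invertible in $k$. Is the $n$-torsion of $K_0(X\al)^{G_k}$ finite?
\end{problem}

\end{document}
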